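\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathscr F}
\def\OO{\mathscr O}
\def\un{{\mathrm{univ}}}
\def\til{\widetilde}
\def\ol{\overline}

\begin{document}

\title{Pseudo--Anosov flows almost transverse to taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a co--orientable taut foliation of a closed orientable $3$--manifold whose fundamental group contains no $\Z\oplus\Z$. We prove that $\F$ is almost transverse to a pseudo--Anosov flow, as conjectured by Thurston and Calegari. The flow can be taken to have a singular orbit. Moreover $\F$ is transverse to a pair of very full genuine laminations, even when it is the weak stable foliation of an Anosov flow.
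\end{abstract}

\maketitle

\section{Introduction}

A foliation divides a $3$--manifold into surfaces, but does not say how to pass from one surface to the next. Any transverse flow does this, and there are too many such flows for a typical one to carry much information. One would like a flow whose dynamics is tied to the topology of the manifold. For an atoroidal surface bundle, the suspension of the pseudo--Anosov monodromy is such a flow. In this paper we construct its analogue for an arbitrary co--orientable taut foliation.

\subsection{Flows transverse to foliations}

A conjecture going back to Thurston \cite{Th} and Calegari \cite{C06} asserts that a co--orientable taut foliation $\F$ of a closed atoroidal $3$--manifold is {\em almost transverse} to a pseudo--Anosov flow. This means that it is transverse after some singular orbits have been blown up to unions of annuli. For a recent statement see \cite[Conjecture 0.3]{MZ}.

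Calegari \cite{C00} and Fenley \cite{F02} proved the conjecture for $\R$--covered foliations, and Calegari \cite{C03} proved it for foliations with one--sided branching. For finite depth foliations it is a largely unpublished theorem of Gabai and Mosher \cite{Mo}, which is being written up by Landry and Tsang; see \cite{LT}. A co--orientable weak foliation of an Anosov flow can be tilted to be transverse to that flow, as observed by Fenley; see \cite{BT}.

For a general $\F$ the closest result is the main theorem of \cite{C06}. It produces a pair of very full genuine laminations transverse to $\F$, unless $\F$ has two--sided branching and is the weak stable foliation of an Anosov flow. It does not produce a flow from these laminations. More recent work starts with an almost transverse flow, and recovers from it a universal circle \cite{LMT2} and the laminations of that circle \cite{Br}.

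\subsection{Statement of results}

\begin{thmA}
Every co--orientable taut foliation $\F$ of a closed, orientable, algebraically atoroidal $3$--manifold $M$ is almost transverse to a pseudo--Anosov flow with at least one singular orbit.
\end{thmA}

On the way we remove the exceptional case from the theorem of \cite{C06}.

\begin{thmB}
Every such $\F$ is transverse to a pair of very full genuine laminations $\Lambda^\pm$.
\end{thmB}

No transverse smoothness of $\F$ is assumed, and flows and transversality are understood topologically. We quote the $\R$--covered case of theorem A and prove all the others together. In particular the proof does not use the Gabai--Mosher theorem, and recovers it. Combined with the finiteness theorem of Gabai and Li \cite{GL}, theorem A shows that finitely many flows account for all co--orientable taut foliations of $M$.

The proof uses only one lamination. We show that each of its leaves has a distinguished point at infinity, and we flow towards that point.

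\S\ref{background} collects the results we quote. In \S\ref{circle} we modify the universal circle of Thurston and Calegari--Dunfield \cite{CD}, so that sections which descend to the same point continue together. In \S\ref{directed} we find the distinguished ideal points, for a general class of laminations transverse to $\F$. In \S\ref{lamination} we obtain such a lamination from our circle, and prove theorem B. In \S\ref{dynamics} we show that the closed orbits on the boundary of a complementary region all run in the same direction. This step, and the proof that the lamination is genuine, are where the choice of circle matters. In \S\ref{flow} we collapse the complementary regions to get a pseudo--Anosov flow, and prove theorem A.

Several ideas are borrowed. The lamination of the circle, and the fact that its leaves branch in only one direction, are from \cite{C06}. So is the idea of flowing towards an ideal point, used there in the leaves of $\F$. Collapsing complementary regions to get a flow follows \cite{Mo,C00,F02}. In \S\ref{flow} we rebuild $\F$ from the shadows of its leaves in the orbit space, which reverses the analysis of \cite{F09,LMT2}.

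\subsection{Notation}

Throughout, $M$ and $\F$ are as in theorem A, and $\Gamma=\pi_1(M)$. {\em Atoroidal} means that $\Gamma$ contains no $\Z\oplus\Z$. {\em Taut} means that no leaf is a sphere and some closed transversal meets every leaf; thus $M$ is irreducible and aspherical. A tilde denotes the lift to the universal cover. Leaves of $\til\F$ are written $\lambda,\mu,\nu$, and leaves of a lifted transverse lamination are written $\Pi$. Balls $B(x,R)$ are taken in leaves.

\section{Foliations, circles and flows}\label{background}

A general reference for this section is \cite[\S\S3--4]{C06}. Every essential lamination of $M$, including $\F$, can be isotoped to have smooth leaves \cite{C01}, and then has a continuous leafwise hyperbolic metric \cite{Can}. We always use such metrics. A lamination is {\em very full} and {\em genuine} if it is essential and its complementary regions are ideal polygon bundles over $S^1$, some polygon having at least three sides.

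\subsection{The leaf space}

The leaf space $L$ of $\til\F$ is an oriented simply connected $1$--manifold, partially ordered by positive transversals. The {\em level} of a point of $\til M$ is its image in $L$. We write $L^\pm(\lambda)$ for the two components of $L\setminus\lambda$. By tautness, for any $\lambda,\mu$ there is $\gamma\in\Gamma$ with $\gamma\mu<\lambda$.

Two distinct leaves are {\em nonseparated} if they are limits of the same end of an open interval, their {\em stem}. The stem lies below both leaves or above both. Any two leaves are joined by a unique {\em broken path}. This is a finite sequence of monotone arcs and {\em jumps} between nonseparated leaves, which crosses each intermediate leaf from one side to the other. A connected open subset of $L$ contains the broken path between any two of its points. So it is simply connected, and intersections of such subsets are connected.

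A set $J\subset L$ {\em branches upwards} if it contains two incomparable leaves with a common lower bound in $L$. Suppose $J$ is open and connected and does not branch upwards. Then any two elements of $J$ have an upper bound in $J$. For $\lambda\in J$, the elements of $J$ above $\lambda$ form an interval, and every element of $J\cap L^-(\lambda)$ is less than $\lambda$.

If $\F$ is not $\R$--covered then $L$ branches upwards for some co--orientation. {\em Except in the final deductions of theorems A and B, we assume that $L$ branches upwards.}

\subsection{Markers}

An {\em $\epsilon$--marker} for an essential lamination $X$ is a continuous family of geodesic rays $r_z$, one in each leaf of $\til X$ through a nondegenerate compact transversal, parameterized so that for each $t$ the points $r_z(t)$ lie on a transversal of diameter less than $\epsilon$. The next lemma is the leaf pocket theorem of Thurston and Calegari--Dunfield. We recall the proof from \cite[\S5]{CD}, because we need to prescribe a side.

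\begin{lem}\label{pocket}
Let $\lambda$ be a leaf of $\til X$, and fix a side on which it is not isolated. For any $\epsilon>0$, the endpoints of $\epsilon$--markers extending from $\lambda$ to that side are dense in $S^1_\infty(\lambda)$.
\end{lem}
\begin{proof}
Let $H\subset\lambda$ be a half--plane. Larger and larger balls in $H$ accumulate in $M$ on a sublamination, which contains a minimal set. Since $M\ne T^3$, some leaf of this set is not a plane (see \cite[\S4.2]{C06}), and so contains a simple closed geodesic $\alpha$. Let $P$ be a thin embedded band transverse to $X$ with core $\alpha$. On each side of a lift of $\alpha$, the holonomy in one of the two directions maps a short transversal into itself. So wherever $\lambda$ meets a lift of $P$ near its core, the intersection contains a ray along which the nearby leaves on the chosen side stay in the band. If $P$ is thin these rays are nearly geodesic, and they straighten to an $\epsilon$--marker.

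By minimality, for each $k$ there is $r$ such that $H$ contains balls of radius $r$, arbitrarily far from $\partial H$, which meet $k$ distinct lifts of $P$ in this way. Those of the $k$ rays which leave $H$ all pass through one ball of fixed radius. Distinct lifts of $P$ are a definite distance apart, so for large $k$ some ray stays in $H$.
\end{proof}

\subsection{Universal circles}

The circles $S^1_\infty(\lambda)$ form a bundle over $L$. A {\em universal circle} is a circle $S^1_\un$ with a faithful orientation preserving action of $\Gamma$, and an equivariant, jointly continuous family of degree one monotone maps $\phi_\lambda:S^1_\un\to S^1_\infty(\lambda)$, satisfying one further condition. The {\em core} of $\phi_\lambda$ is the perfect set where it is not locally constant, and the condition is that this core lies in a single fiber of $\phi_\mu$ whenever $\lambda$ and $\mu$ are incomparable. Universal circles exist \cite[Theorem 6.2]{CD}. One is {\em minimal} if the maps $\phi_\lambda$ separate its points.

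Let $K(\lambda)$ be the closure of the union of the cores of the $\phi_\mu$ with $\mu\in L^+(\lambda)$. A {\em chord} is an unordered pair of distinct points of $S^1_\un$. A {\em boundary chord} of $K(\lambda)$ is the boundary of a complementary interval. Let $\Lambda^+_\un$ be the closure of the set of all boundary chords of all $K(\lambda)$. If $\phi_\lambda$ does not collapse a chord $l$, we regard $\phi_\lambda(l)$ as a geodesic in $\lambda$.

\begin{thm}[Calegari]\label{calegari}
For a minimal universal circle the following hold.
\begin{enumerate}
\item $\Lambda^+_\un$ is nonempty and invariant, and no two of its chords link.
\item If $\lambda,\mu$ are incomparable and have a common lower bound, then $K(\lambda)$ and $K(\mu)$ are unlinked.
\item A boundary chord of $K(\lambda)$ is collapsed by $\phi_\mu$ unless $\mu<\lambda$.
\item If the geodesics $\phi_\lambda(\Lambda^+_\un)$ foliate $\lambda$ for every $\lambda$, then in each $\lambda$ they have a common endpoint.
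\end{enumerate}
\end{thm}

These are theorem 5.2.3, case (i) of its proof, lemma 5.2.2 and lemma 5.5.5 of \cite{C06}. By continuity, $\phi_\lambda$ collapses every complementary interval of $K(\lambda)$. Together with (1) this gives:
\begin{equation}\label{endsinK}
\text{if $\phi_\lambda$ does not collapse $l\in\Lambda^+_\un$, then $l\subset K(\lambda)$.}
\end{equation}

\subsection{Recognizing a foliation}

The following is a version of the familiar principle that a foliation with contractible holonomy covers is determined by its transverse structure.

\begin{lem}\label{recognize}
Let $\F'$ be a foliation of a closed aspherical $3$--manifold $M'$ with fundamental group $\Gamma$. Suppose the leaf space of $\til\F'$ is equivariantly homeomorphic to $L$. Then there is an equivariant homeomorphism $\til M\to\til M'$ preserving levels. It is a bounded leafwise distance from any continuous equivariant map which preserves levels.
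\end{lem}
\begin{proof}
The action on $L$ shows that $\F'$ is taut, so it has a leafwise hyperbolic metric. A small chart of $\til M$ has a level preserving map to a transversal in $\til M'$. Average such maps with an equivariant partition of unity, using the center of mass in each leaf. This gives a continuous equivariant level preserving map $h$, and there is a similar map in the other direction. By compactness, such maps are uniformly coarsely Lipschitz on leaves, and any two with the same source and target are a bounded leafwise distance apart. So $h$ is a uniform quasi--isometry on leaves. Its boundary values depend continuously on the leaf, by stability of quasigeodesics. The Douady--Earle extension \cite{DE} is continuous and conformally natural, and extends homeomorphisms of the circle to homeomorphisms of the disk. Apply it in every leaf.
\end{proof}

\subsection{Pseudo--Anosov flows and their blowups}\label{blowups}

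We use topological pseudo--Anosov flows, as in \cite{BM}. By Inaba--Matsumoto \cite{IM} and Paternain \cite{Pa}, these are exactly the expansive flows without fixed points on closed $3$--manifolds. For such a flow, the universal cover is a line bundle over the orbit space $\OO$, which is a plane \cite{FM}.

We recall Mosher's {\em dynamic blowup}; see \cite{FM} and \cite[\S3]{LMT1}. In a section at an $n$--pronged singular orbit, the stable and unstable prongs form a star of $2n$ rays, directed alternately in and out. Let $T$ be a finite directed planar tree with the same $2n$ rays, invariant under the rotation given by the first return. Suppose each vertex has valence at least $4$, with edges directed alternately in and out. The blowup replaces the star by $T$. Each vertex gives a closed orbit running in the direction of the singular orbit. Each compact edge gives an annulus, whose orbits run from its initial vertex orbit to its terminal one. A forward half--orbit which stays close to a vertex orbit lies on that orbit or on an incoming edge or prong, and symmetrically for backward half--orbits.

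Collapsing the annuli semiconjugates the new flow to the old one. The universal cover is again a line bundle over a plane $\OO^\sharp$. The map $\OO^\sharp\to\OO$ collapses the compact part of each copy of $T$ and is a homeomorphism elsewhere. It takes the $2n$ complementary sectors of $T$ to the {\em quadrants} at the singular point. A foliation is {\em almost transverse} to a flow if it is transverse to some dynamic blowup.

\section{Choosing a universal circle}\label{circle}

We adapt the construction of special sections in \cite[\S6]{CD}. There, the continuation of a section which touches a marker may depend on the side from which it came. We use a rule which depends only on the present position.

Let $E\to L$ be the fiberwise universal cover of the bundle of ideal circles. Write $E_\lambda$ for its fibers and $p\mapsto p+1$ for the deck translation. Each element of $\Gamma$ lifts to $E$, uniquely up to deck translation. Taking endpoints, and all their lifts, we regard markers of $\F$ as sections of $E$ over compact intervals.

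\subsection{Thin markers}

Fix $\epsilon$ as in the next lemma. In this section ``marker'' means $\epsilon$--marker.

\begin{lem}\label{thin}
For small $\epsilon$ the following hold.
\begin{enumerate}
\item Two markers which meet agree on their common domain.
\item Let $\lambda,\lambda'$ be nonseparated, and consider markers extending from them into the stem. There are $p\in E_\lambda$ and $p'\in E_{\lambda'}$, on no such marker, such that markers from $(p-1,p)$ converge along the stem to $p'$, and markers from $(p',p'+1)$ converge to $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Take any universal circle, and regard its points $z$ as sections $\lambda\mapsto\phi_\lambda(z)$. We claim that for small $\epsilon$, a section which meets a marker contains it. Otherwise there are $\epsilon_n$--markers with $\epsilon_n\to0$, and points $z_n$ which agree with the $n$th marker at a level $\lambda_n$ but not at a level $\mu_n$. From far out on the marker, $z_n$ is seen straight ahead in $\lambda_n$ and almost straight behind in $\mu_n$. After translating by $\Gamma$ and passing to a subsequence, the two rays converge to the same ray and $z_n$ converges. This contradicts the continuity of $\phi$. The claim follows, and implies (1).

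The core of $\phi_{\lambda'}$ lies in a fiber $\phi_\lambda^{-1}(p)$, and $\phi_{\lambda'}$ takes a constant value $p'$ off this fiber. So $(\phi_\lambda,\phi_{\lambda'})$ lifts to a staircase with unit steps. For suitable lifts of $p,p'$, it contains $[p-1,p]\times p'$ and $p\times[p',p'+1]$. With the claim, this gives the convergence in (2). Markers from $\lambda$ and from $\lambda'$ are disjoint, since otherwise these leaves would come within $3\epsilon$ of each other and be comparable. A section containing a marker from $(p',p'+1)$ passes through $p$. By the claim, $p$ is therefore on no marker extending into the stem. The same holds for $p'$.
\end{proof}

\subsection{Descent}

\begin{construct}
Let $\mu\le\lambda$. Consider sections $s$ of $E$ over $[\mu,\lambda]$, not necessarily continuous, with the values $\pm\infty$ allowed. Call $s$ {\em admissible} if
$$s(\nu)\le m(\nu)\quad\Longrightarrow\quad s(\nu')\le m(\nu')$$
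for every marker $m$ and all $\nu'<\nu$ in the common domain. A supremum of admissible sections is admissible. So for $q\in E_\lambda$ there is a greatest admissible section with value $q$ at $\lambda$. Call it the {\em descent} of $q$, and denote its value at $\mu$ by $D_{\lambda\mu}q$, or just $Dq$.
\end{construct}

An admissible section can be extended downwards by $-\infty$. So such sections exist, and the descent does not depend on the lower end of the interval.

\begin{lem}\label{descent}
\leavevmode
\begin{enumerate}
\item The maps $D_{\lambda\mu}$ are finite, nondecreasing and equivariant, commute with $+1$, and satisfy $D_{\nu\mu}D_{\lambda\nu}=D_{\lambda\mu}$.
\item Descents are continuous. A descent which meets a marker follows it from then on.
\item In lemma~\ref{thin}(2), suppose the stem is below. If $q\in[p-1,p)$ and $q'\in[p',p'+1)$, then $Dq<Dq'<Dq+1$ near the top of the stem. In particular, a descent from $\lambda$ and a descent from $\lambda'$ cannot agree there.
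\end{enumerate}
\end{lem}
\begin{proof}
Monotonicity and invariance are immediate. Restrictions and concatenations of admissible sections are admissible, which gives the composition law. A marker is admissible by lemma~\ref{thin}(1), and no admissible section starting on it exceeds it. So descents follow markers. By lemma~\ref{pocket}, any compact interval can be divided into finitely many intervals spanned by markers. Over each of these a descent is trapped between two lifts of the marker, so it is finite. Similarly, on either side of any level it is trapped between markers passing arbitrarily close to it. So it is continuous.

For (3), choose a marker $m$ from a point of $(q,p)$. Near the top of the stem $Dq<m$. Since $m$ converges to $p'$, and $p'$ is on no marker extending downwards, the section equal to $p'$ at $\lambda'$ and to $m$ on the stem is admissible. Hence $m\le Dp'\le Dq'$. The other inequality is symmetric.
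\end{proof}

\subsection{The circle}

\begin{thm}\label{markov}
There is a minimal universal circle with the following property. If $z\in K(\lambda)$ is interior to a fiber of $\phi_\lambda$, then $\phi_\mu(z)=D_{\lambda\mu}\phi_\lambda(z)$ for all $\mu<\lambda$.
\end{thm}
\begin{proof}
A {\em cut} in $E_\lambda$ is a set $q^-=(-\infty,q)$ or $q^+=(-\infty,q]$. Order points and cuts together so that $q^-<q<q^+$, and say that all three have {\em position} $q$. We shall carry a datum along each broken path. It is a point at leaves crossed downwards, and a cut at leaves crossed upwards.

Down a monotone arc, apply $D$. Up a monotone arc, take the preimage under $D$. At a jump between $\lambda$ and $\lambda'$, with $p,p'$ as in lemma~\ref{thin}, divide the data leaving these leaves into blocks
$$P_k=[p+k-1,\,p+k),\qquad P'_k=[p'+k,\,p'+k+1).$$
Send $P_k$ to $p'+k$ or $(p'+k)^-$, whichever has the required type. Likewise send $P'_k$ to $p+k$ or $(p+k)^-$. All these maps are nondecreasing. They have three further properties.

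(a) {\em Data from $P_k,P'_k,P_{k+1}$, carried into the stem, lie weakly in this order.} If the stem is below, this is lemma~\ref{descent}(3). If it is above, suppose a point descends to the left of $p$. It is then eventually to the left of each marker from $(p',p'+1)$, so it descends to a point $\le p'$. Thus the preimage of a cut in $P_0$ is contained in that of a cut in $P'_0$. The other comparison is symmetric.

(b) {\em The datum arriving at a leaf is determined by the data $u_\nu$ on nearby leaves $\nu$ on the side of arrival. From above, it is the limit of their positions. From below, it is the cut consisting of those $q$ with $Dq<u_\nu$ for all nearby $\nu$.} This is clear on monotone arcs. After a jump with stem below it is lemma~\ref{descent}(3). After a jump with stem above, note that the preimage of a cut in $P_0$ contains the markers from $(p'-1,p')$ and omits those from $(p',p'+1)$.

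(c) {\em If two data are carried in opposite directions along a broken path, the same one is smaller at every leaf of the path.} They have opposite types, so they are never equal. On a monotone arc the assertion is the definition of a preimage. At a jump, a datum from $P_k$ is smaller than one from $P'_m$, at either end, exactly when $k\le m$.

Now let $x\in E_\alpha$. Leave $\alpha$ downwards with the point $x$ and upwards with the cut $x^-$, and carry these to every leaf. Their positions form a section $s_x$ of $E$. A cut carried upwards contains a marker at all levels or at none, so its position varies continuously. With (b), this shows that $s_x$ is continuous.

We claim that $s_x\le s_y$ everywhere or $s_y\le s_x$ everywhere. Let $y\in E_\beta$. The case $\alpha=\beta$ is clear. Otherwise, by (c), we may suppose that the datum of $x$ is smaller along the broken path from $\alpha$ to $\beta$. No point or cut lies strictly between $q^-$ and $q$, so the weak inequality survives the change of type at $\alpha$ and at $\beta$. By (a) it holds on the stem of each jump of the path. By (b) it then holds at any leaf off the path which is nonseparated from a leaf on it. From these places onwards the two data are carried by the same nondecreasing maps. This proves the claim.

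Take the pointwise closure of the set of sections $s_x$. It is totally ordered and order complete. It has no consecutive elements, since some $s_x$ passes through each point of $E$. Trapping between the $s_x$ shows that its elements are continuous, and that evaluation is jointly continuous. Since $L$ is separable, this ordered set is therefore a line. Let $S^1_\un$ be its quotient by $+1$, and let $\phi_\lambda$ be evaluation at $\lambda$. These maps are monotone and equivariant, and separate points.

The core of $\phi_\lambda$ lies in the closure of $\{s_x:x\in E_\lambda\}$. If $\mu$ is incomparable with $\lambda$, the broken path between them contains a jump, after which these sections all agree modulo $1$. So the core lies in one fiber of $\phi_\mu$. If $\gamma$ acts trivially on $S^1_\un$, it follows that $\gamma\lambda$ is comparable with $\lambda$ for every $\lambda$. This forces $\gamma$ to fix both leaves of a nonseparated pair. It acts trivially on their ideal circles, so $\gamma=1$. Thus we have a minimal universal circle.

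Finally, any $z\in K(\lambda)$ is a limit of sections $s_x$ based in $L^+(\lambda)$. Each of these arrives at $\lambda$ as a point and continues below $\lambda$ by descent. If $z$ is interior to its fiber, that point is eventually $\phi_\lambda(z)$.
\end{proof}

From now on $S^1_\un$ denotes this circle.

\section{Directed laminations}\label{directed}

\subsection{Funnels}

\begin{defn}
A minimal lamination $\Lambda$ of $M$ is {\em directed} if the following hold.
\begin{enumerate}
\item Near $\Lambda$ there are charts $(u,v,w)$ in which plaques of $\F$ have $w$ constant and plaques of $\Lambda$ have $v$ constant. The $v$--lines form a foliation of a neighborhood of $\Lambda$, whose arcs we call {\em horizontal}.
\item Each leaf $\Pi$ of $\til\Lambda$ is a plane. It meets each lifted chart in at most one plaque, and each leaf of $\til\F$ in at most one line.
\item The set $J(\Pi)$ of levels met by $\Pi$ does not branch upwards.
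\end{enumerate}
\end{defn}

Let $\Lambda$ be directed. By (2) it has no compressing disk or monogon, and is essential. A compact leaf would be an incompressible torus or Klein bottle, so there is none, and no leaf is isolated on both sides. For $\lambda\in J(\Pi)$, let $\Pi^\pm(\lambda)$ be the two open sides of the line $\Pi\cap\lambda$. By (3), $\Pi^-(\lambda)$ consists of the points of $\Pi$ at levels less than $\lambda$. Closures of these sets are taken in $\Pi\cup S^1_\infty(\Pi)$.

Index the leaves near $\Pi$ as $\Pi_z$, where $z$ lies on a horizontal arc. Suppose this arc can be carried by holonomy over a convex set $X\subset\Pi$, keeping its diameter below a small constant $\epsilon_0$. We then get level preserving maps $\pi_z:X\to\Pi_z$, which we call {\em transport}. They are nearly isometric on large balls, so they are uniform quasi--isometric embeddings. By lemma~\ref{pocket}, on a nonisolated side of $\Pi$ there is a dense set of ideal points such that any ray or geodesic ending in this set can be transported to all sufficiently near leaves.

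\begin{defn}\label{funnel}
$\Lambda$ is {\em funneled} if there is a continuous equivariant choice of points $a(\Pi)\in S^1_\infty(\Pi)$ with the following property. For every $\eta>0$ there is $R$ such that, for every $x\in\Pi$, some level $\lambda$ meeting $B(x,R)$ has $\Pi^+(\lambda)$ within $\eta$ of $a(\Pi)$ in the disk model centered at $x$.
\end{defn}

Say that a subset of $\Pi$ is {\em bounded above} if it lies in some $\Pi^-(\lambda)$. Compact sets are bounded above, and finite unions preserve the property.

\begin{lem}\label{criterion}
Suppose some leaf contains two quasigeodesic rays with distinct endpoints which are bounded above. Then $\Lambda$ is funneled.
\end{lem}
\begin{proof}
Some $\Pi^-(\lambda)$ contains both rays and an arc joining them. Since $\Pi^+(\lambda)$ is connected, $\Pi^-(\lambda)$ then contains a half--plane. Choose a geodesic in this half--plane which can be transported to all nearby leaves $\Pi_z$ on one side. These leaves meet $\lambda$, and the transported geodesics lie in $\Pi_z^-(\lambda)$. The leaves $\Pi_z$ cover an open subset of $\til\Lambda$. By minimality and compactness there is therefore $R_0$ such that, for every $x\in\til\Lambda$, the ball $B(x,R_0)$ meets a uniform quasigeodesic and also a level above that quasigeodesic.

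Given $x\in\Pi$ and $\eta$, apply this at the points of a circle of large radius $r=r(\eta)$ about $x$. In the disk model centered at $x$, at least one half of each resulting quasigeodesic has very small diameter. These halves, together with $B(x,r+R_0)$, cut $\Pi$ into pieces of diameter less than $\eta$. If $\lambda\in J(\Pi)$ is any level above this ball, then $\Pi^+(\lambda)$ lies in one piece. Any finitely many of the sets $\ol{\Pi^+(\lambda)}$ contain another, so they intersect in a single ideal point $a(\Pi)$.

Choose $\lambda$ above $B(x,r+R_0+1)$, and a point $y\in\Pi\cap\lambda$. The same $\lambda$ works for all $x'$ near $x$, and it meets the leaf of $x'$ near $y$. This proves that $a$ is continuous. By compactness it also gives a uniform $R$.
\end{proof}

\subsection{Complementary regions}

\begin{lem}\label{cyclic}
The stabilizer of every leaf $\Pi$ is cyclic, possibly trivial.
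\end{lem}
\begin{proof}
The stabilizer is discrete and torsion free, and has no parabolics since $M$ is compact. If it is not cyclic, it fixes no ideal point. Let $h\ne1$ belong to it. If $\lambda\in J(\Pi)$ is above both $\mu$ and $h^{-1}\mu$, then $\lambda$ and $h\lambda$ are comparable; replacing $h$ by its inverse, assume $h\lambda\le\lambda$. Join a point $x\in\Pi\cap\lambda$ to $hx$ at levels $\le\lambda$. The forward translates of this arc form a quasigeodesic ray which is bounded above. Some translate of the ray has a different endpoint. By lemma~\ref{criterion} the stabilizer fixes $a(\Pi)$, a contradiction.
\end{proof}

We shall twice use the following observation.
\begin{equation}\label{growth}
\parbox{0.85\textwidth}{The preimage of a compact ball or solid torus in $M$ does not contain arbitrarily large balls of leaves of $\til\Lambda$ or $\til\F$.}
\end{equation}
Indeed, such a ball of radius $r$ would meet $O(r)$ charts, each in one plaque, and so have area $O(r)$.

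The boundary leaves of a component of $\til M\setminus\til\Lambda$ are called its {\em sides}.

\begin{lem}\label{regions}
Each complementary region of $\Lambda$ is an $I$--bundle over a noncompact surface, or an ideal $n$--gon bundle over $S^1$ with $n\ge3$. There are finitely many of the latter. Outside a compact ball or solid torus, each region is fibered by horizontal arcs whose diameters tend to zero at infinity.
\end{lem}
\begin{proof}
The completion of a region is the union of a compact gut and interstitial $I$--bundles with horizontal fibers, and only finitely many regions need a gut \cite{GO}. By lemma~\ref{cyclic} and orientability, the boundary components are planes and annuli. So we may enlarge the gut until it is connected and every interstice has base $S^1\times[0,\infty)$. The boundary of the gut then consists of spheres and tori. Push it slightly into the region.

Each sphere bounds a ball. Each torus contains an essential curve of $M$, so it bounds a solid torus. The connected set $\Lambda$ lies outside this ball or solid torus, by \eqref{growth}. Hence the gut is itself a ball with one interstice, or a solid torus with parallel essential interstitial annuli. There cannot be just one side upstairs, since a horizontal arc meets a leaf only once.
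\end{proof}

\subsection{Directed laminations are funneled}

\begin{thm}\label{funneled}
Every directed lamination is funneled.
\end{thm}
\begin{proof}
Suppose not. By lemma~\ref{criterion}, each leaf has at most one ideal point which is the end of a quasigeodesic ray bounded above. Put
$$Z(\Pi)=\{\mu\in L:\ \mu\le\lambda\text{ for some }\lambda\in J(\Pi)\}.$$
A ray in $\Pi$ which is not bounded above meets every level of $J(\Pi)$ above its initial point. So the levels it meets determine $Z(\Pi)$.

Choose three rays in some $\Pi$, with distinct endpoints, which can be transported to all nearby $\Pi_z$ on one side. For each $z$, one of them is bounded above in neither leaf. Hence $Z(\Pi_z)=Z(\Pi)$. By minimality, $Z$ is locally constant on $\til\Lambda$, and by compactness it is uniformly so. Consecutive sides of a complementary region come arbitrarily close, by lemma~\ref{regions}. So $Z$ extends to a locally constant function on $\til M$, and is constant.

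Its value is a nonempty invariant subset of $L$ which is closed downwards. By tautness it is all of $L$. Thus any two leaves have a common upper bound. This is impossible, since $L$ branches upwards.
\end{proof}

\section{Constructing the lamination}\label{lamination}

\subsection{Separating the leaves}

Distinct chords of $\Lambda^+_\un$ may give the same geodesic in a leaf. The following variant of the splitting in \cite[\S5.3]{C06} separates them.

\begin{construct}
For $x\in\til M$ at level $\lambda$, let $n_x$ be the probability measure on $S^1_\un$ which $\phi_\lambda$ takes to visual measure at $x$. Fix a nonatomic probability measure $n$ of full support on $S^1_\un$. Fix a leafwise smooth function $\rho\ge0$ of compact support on $\til M$ whose translates sum to $1$. For small $\eta>0$ put
$$m_x=(1-\eta)\,n_x+\eta\sum_{\gamma\in\Gamma}\rho(\gamma^{-1}x)\,\gamma_*n .$$
These measures are nonatomic, have full support, and depend continuously and equivariantly on $x$. For $l\in\Lambda^+_\un$, let $\Sigma(l)$ be the set of $x$ for which both arcs bounded by $l$ have $m_x$--measure $1/2$.
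\end{construct}

\begin{lem}\label{split}
The set $\Sigma(l)\cap\lambda$ is empty if $\phi_\lambda$ collapses $l$. Otherwise it is a single line, $O(\eta)$--close in $C^1$ to $\phi_\lambda(l)$. The components of the $\Sigma(l)$ cover the leaves of a nonempty lamination of $M$, and any minimal sublamination is directed.
\end{lem}
\begin{proof}
Consider the $n_x$--measure of an arc bounded by $l$, as a function of $x\in\lambda$. If $l$ is collapsed it is constantly $0$ or $1$. Otherwise it is a fixed monotone function of signed distance to $\phi_\lambda(l)$, with value $1/2$ and nonzero derivative at distance zero. Passing to $m_x$ changes it by $O(\eta)$ in $C^1$. This proves the first two assertions.

Two distinct unlinked chords cannot both bisect a measure of full support, so the $\Sigma(l)$ are disjoint. If $x_k\in\Sigma(l_k)$ and $x_k\to x$, then $l_k$ converges to a chord bisecting $m_x$, since $m_x$ has no atoms. So their union is closed. It is nonempty because $S^1_\un$ is minimal.

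The normals to the geodesics $\phi_\lambda(l)$ form a continuous line field on a closed set. Approximate it by a leafwise smooth field on a neighborhood independent of $\eta$, and call its integral curves horizontal. In a chart with these curves as $v$--lines, the sets $\Sigma(l)$ are disjoint graphs over the $(u,w)$--plane, varying continuously with $l$. So they form a lamination satisfying the first two conditions for being directed. Here each leaf is a plane because it is a line bundle over a connected open subset of $L$.

By theorem~\ref{calegari}(3), the set of levels at which a boundary chord is not collapsed does not branch upwards. Not being collapsed at a given level is an open condition on chords. So the same holds for limits of boundary chords.
\end{proof}

Fix a minimal sublamination $\Lambda_0$. We call $l$ the {\em label} of a leaf contained in $\Sigma(l)$. Labels vary continuously. Let $V$ be a component of $\til M\setminus\til\Lambda_0$. The {\em outer arc} of a side of $V$ is the arc bounded by its label which has $m_x$--measure less than $1/2$ for $x\in V$ near that side. Sides which meet a common level have outer arcs with disjoint interiors.

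\begin{lem}\label{sections}
Every leaf $\lambda$ of $\til\F$ meets $\til\Lambda_0$. If $V\cap\lambda$ is nonempty, it is a disk with at least two sides. If there are two, their geodesics coincide; otherwise their geodesics bound an ideal polygon. If $V$ has at least three sides, so does some $V\cap\lambda$.
\end{lem}
\begin{proof}
The set $V\cap\lambda$ is cut out of $\lambda$ by finitely many disjoint lines. The images of their outer arcs cover $S^1_\infty(\lambda)$. For otherwise $V\cap\lambda$ contains a half--plane, and so contains arbitrarily large balls far from its sides, contrary to lemma~\ref{regions} and \eqref{growth}. This proves all but the last assertion. Meeting a given side is an open condition on $\lambda$. So if there are always two sides, they are always the same two.
\end{proof}

\subsection{The lamination is genuine}

\begin{thm}\label{genuine}
Some complementary region of $\til\Lambda_0$ has at least three sides.
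\end{thm}
\begin{proof}
Otherwise every point of every $\lambda$ is within $O(\eta)$ of the geodesic of a leaf of $\til\Lambda_0$, by lemma~\ref{sections}. So these geodesics foliate $\lambda$. By theorem~\ref{calegari}(4) they have a common endpoint $\theta(\lambda)$, which varies continuously. The label of each leaf $\Pi$ has an endpoint $e(\Pi)$ with $\phi_\lambda(e(\Pi))=\theta(\lambda)$ for all $\lambda\in J(\Pi)$.

Suppose $e$ is constant on some open subset of $\til\Lambda_0$. As in the proof of theorem~\ref{funneled}, it is then constant everywhere. By \eqref{endsinK} its value lies in every $K(\lambda)$. By tautness and branching, there are three pairwise incomparable leaves with a common lower bound. Their sets $K(\lambda)$ are perfect, so two of them accumulate at $e$ from the same side. This contradicts theorem~\ref{calegari}(2).

So $e$ is nowhere locally constant. For every $\lambda$, some leaf $\Pi$ meeting $\lambda$ therefore has $e(\Pi)$ interior to the fiber over $\theta(\lambda)$. By \eqref{endsinK} and theorem~\ref{markov}, $\theta(\mu)=D_{\lambda\mu}\theta(\lambda)$ for $\mu$ slightly below $\lambda$. Applied to two nonseparated leaves with stem below, this contradicts lemma~\ref{descent}(3).
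\end{proof}

\begin{lem}\label{follow}
Let $\Pi$ be a side of a region $V$ with at least three sides. Let $e$ be an endpoint of its label, and let $\lambda\in J(\Pi)$. Suppose the geodesics in $\lambda$ of all leaves $\Pi_z$ near $\Pi$ have $p=\phi_\lambda(e)$ as an endpoint. Then $\phi_\mu(e)=D_{\lambda\mu}p$ for all $\mu<\lambda$.
\end{lem}
\begin{proof}
Let $e_z$ be the endpoint near $e$ of the label of $\Pi_z$. The points $e_z$ converge monotonically to $e$, and lie in the fiber over $p$. If they are all different from $e$, they are eventually interior to this fiber. The lemma then follows from \eqref{endsinK}, theorem~\ref{markov} and continuity.

Otherwise $e_z=e$ for all nearby $z$. Consider the double cover of $\Lambda_0$ given by choosing an endpoint of the label. It is minimal, or a disjoint union of two minimal sets. On the minimal set containing $(\Pi,e)$, the chosen endpoint is locally constant in the universal cover, and uniformly so. This minimal set is open, and consecutive sides of $V$ come arbitrarily close. Going around $V$, we find that $e$ belongs to the label of every side. But some $V\cap\mu$ gives an ideal polygon, and its sides have no common endpoint.
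\end{proof}

\subsection{Removing product regions}\label{collapse}

By lemma~\ref{sections}, the regions with two sides are fibered by short horizontal arcs. Collapse these arcs. By theorem~\ref{genuine} and minimality, the other regions accumulate on every point of $\Lambda_0$. So in each chart the $v$--interval collapses to an interval, and we obtain a chart of the same kind. The quotient is a closed manifold homotopy equivalent to $M$, with a foliation whose leaf space upstairs is $L$. Identify it with $(M,\F)$ by lemma~\ref{recognize}.

The image $\Lambda$ of $\Lambda_0$ is directed, very full and genuine, and all its regions have at least three sides. These regions, their sides and the levels they meet are unchanged. The lines $\Pi\cap\lambda$ remain a bounded distance from the same geodesics. So lemmas~\ref{sections} and \ref{follow} apply to $\Lambda$.

\begin{proof}[Proof of theorem B]
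If $\F$ has two--sided branching, apply this construction to each co--orientation. The other cases are contained in \cite[Theorem A]{C06}.
\end{proof}

\section{The dynamics of $\Lambda$}\label{dynamics}

By theorem~\ref{funneled}, $\Lambda$ carries a continuous flow which moves at unit speed along the geodesics towards $a(\Pi)$. Use upper half--plane coordinates $(\xi,y)$ on $\Pi$ with $a(\Pi)=\infty$. The orbits are the vertical lines, and we denote them by $(\Pi,\xi)$.

If $\Pi$ is a side, its stabilizer fixes $\infty$. So the axis of the stabilizer is an orbit, which we take to be $\xi=0$. The two {\em half--leaves} on either side of the axis run into the two adjacent cusps of the complementary region.

\subsection{Orbits and levels}

\begin{lem}\label{transport}
Let $\Delta\subset\Pi$ be a half--plane whose closure omits $a(\Pi)$. Then $\Delta$ can be transported to all leaves sufficiently near $\Pi$, along arbitrarily small horizontal arcs.
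\end{lem}
\begin{proof}
$\Delta$ lies in the union of the backward orbits of a compact horocyclic segment. So it suffices to find, for each small $\epsilon$, a $\delta>0$ such that a horizontal arc of diameter less than $\delta$ keeps diameter less than $\epsilon$ along a backward orbit.

A {\em gap} is a horizontal arc meeting $\til\Lambda$ only in its endpoints. There are finitely many boundary leaves in $M$, so a gap is small exactly when its endpoints are far from the axes of their leaves. Suppose the arc first reaches diameter $\epsilon$ at time $-t$. Since $\Lambda$ is compact and nowhere dense, the arc then contains a gap of diameter bounded below in terms of $\epsilon$. An endpoint of this gap is a bounded distance from an axis.

Now run time forwards from $-t$ to $0$. The endpoint stays within $\epsilon$ of an orbit. By uniform continuity, on each unit interval it is close in its own leaf to a true orbit. Far from the axis, the time one map decreases the distance to the axis by at least $1/2$. So the endpoint stays a bounded distance from the axis, independently of $t$. The gap at time $0$ therefore has diameter at least some $\delta(\epsilon)>0$.
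\end{proof}

By stability of quasigeodesics, $\pi_z$ extends to a monotone embedding $\xi\mapsto\xi_z$ of the ideal arc of $\Delta$, jointly continuous in $z$ and $\xi$. We have $\xi_z\ne a(\Pi_z)$, since $\pi_z$ takes backward orbits to approximate backward orbits. So $(z,\xi)\mapsto(\Pi_z,\xi_z)$ is a chart for the space of orbits of $\til\Lambda$. Transports compose, so these {\em product charts} overlap by maps which are locally products.

We now say which levels an orbit ought to cross. Put
$$S(\Pi,\xi)=\{\lambda\in J(\Pi):\ \xi\notin\ol{\Pi^+(\lambda)}\},\qquad I(\Pi,\lambda)=\{\xi:\ \lambda\in S(\Pi,\xi)\}.$$
Thus $\lambda\in S(\Pi,\xi)$ means that $\lambda$ meets $\Pi$, and lies above some half--plane about $\xi$.

\begin{lem}\label{levels}
\leavevmode
\begin{enumerate}
\item $S(\Pi,\xi)$ is a nonempty open interval, closed upwards in $J(\Pi)$.
\item The condition $\lambda\in S(\Pi,\xi)$ is open in $(\Pi,\xi,\lambda)$.
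\item In a product chart, $S(\Pi,\xi)$ and $S(\Pi_z,\xi_z)$ share an initial segment.
\item For $\lambda\in J(\Pi)$, the set $I(\Pi,\lambda)$ is a nonempty open interval.
\end{enumerate}
\end{lem}
\begin{proof}
By definition~\ref{funnel}, there is $R$ such that for every $x=(\xi,y)$ some level $\lambda_x\in S(\Pi,\xi)$ meets $B(x,R)$. Any two elements of $S(\Pi,\xi)$ have a common lower bound, so they are comparable. The set is clearly closed upwards. If it contains $\lambda$, then $B(x,R)\subset\Pi^-(\lambda)$ for small $y$, and so $\lambda_x<\lambda$. This proves (1). For (2), transport a half--plane about $\xi$ lying below $\lambda_x$. For small $y$ the ball $B(x,R)$ lies in the domain of $\pi_z$, so $\lambda_x$ belongs to $S(\Pi_z,\xi_z)$ too. These levels are eventually below any given element of either interval. This proves (3).

Two points of $I(\Pi,\lambda)$ are joined by a line in $\Pi^-(\lambda)$. The set $\Pi^+(\lambda)$ lies on the side of this line containing $a(\Pi)$. So $I(\Pi,\lambda)$ is connected. It is nonempty if $\Pi^-(\lambda)$ contains a ball of radius $R$.

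Suppose there is no such ball, and divide $\Pi\cap\lambda$ into two rays. Outside any compact set, some arc at levels $\le\lambda$ joins one ray to the other. Each of its points is within $R$ of one of the rays. Hence there are points $y_k,y'_k$ going out along the two rays, joined by paths of length at most $2R$ at levels $\le\lambda$. Translate these paths by $\Gamma$ so that they converge to a path with ends at levels $\nu,\nu'$. Both are limits of the translates of $\lambda$. If $\nu=\nu'$, the arcs of $\Pi\cap\lambda$ from $y_k$ to $y'_k$ have bounded diameter, which is false. So $\nu,\nu'$ are nonseparated, and their stem is above, since $\Lambda$ is directed. The limit path must enter this stem. Then the approximating paths rise above $\lambda$, a contradiction.
\end{proof}

\subsection{The tree of a complementary region}\label{tree}

Let $V$ be a component of $\til M\setminus\til\Lambda$, with sides $\Pi_1,\dots,\Pi_n$ in cyclic order. Let $g\ne1$ preserve every side. Write
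$$J_i=J(\Pi_i),\qquad J_{ij}=J_i\cap J_j,\qquad \sigma(\lambda)=\{i:\lambda\in J_i\}.$$
Regard the indices as the corners of a convex $n$--gon. A {\em cell} $v$ is the convex hull of a set $\sigma(\lambda)$ with at least three elements. Let $S(v)$ be the set of levels which give the cell $v$.

\begin{lem}\label{tiling}
Each $S(v)$ is an open interval on which $g$ acts without fixed points. The cells tile the $n$--gon. If $\sigma(\lambda)=\{i,j\}$, then $ij$ is an edge of the tiling.
\end{lem}
\begin{proof}
Consider a nonempty triple intersection $J_i\cap J_j\cap J_k$. It is open, connected and $g$--invariant. It contains no fixed level, since an isometry of infinite order cannot preserve three geodesics. For any of its levels, the core meets the interiors of three disjoint outer arcs. An arc containing this core contains a whole outer arc, so it is not collapsed at any other of these levels. Hence the levels are pairwise comparable, and form an interval. Its intersection with any $J_m$ is connected and $g$--invariant, so is empty or everything. Thus $\sigma$ is constant on it, which proves the first assertion.

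Call $ij$ a {\em link} if $J_{ij}\ne\emptyset$. The sides of the $n$--gon are links. Suppose a link $ij$ crosses a segment $km$ with $k,m\in\sigma(\mu)$. Choose a path in $J_{ij}$ from some $\lambda$ to $g\lambda$. Over it, sweep out arcs in $V$ from $\Pi_i$ to $\Pi_j$. In $V/\langle g\rangle$ this gives a singular annulus joining the cores of these two sides. It meets every arc from side $k$ to side $m$. Therefore $\mu\in J_{ij}$.

It follows that crossing links lie in a common cell, and that cells have disjoint interiors. A face cut out by the links and not covered by a cell would give a cycle of sets $J_i$, in which only consecutive sets meet and no three have a common point. This is impossible, because their union is simply connected. So the cells tile. Finally, if $\sigma(\lambda)=\{i,j\}$, the previous paragraph shows that no link crosses $ij$.
\end{proof}

Let $ij$ be an edge of the tiling. Suppose $J_{ij}$ is not cofinal in $J_i$. Its least upper bound in $J_i$ meets a third side, by lemma~\ref{sections}. So $S(v)$ is cofinal in $J_{ij}$ for a cell $v$ adjacent to $ij$.

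If there is no such cell, $J_{ij}$ is therefore cofinal in both $J_i$ and $J_j$. In that case we introduce an {\em extra vertex} $w$ with indices $i,j$. Take a cell $v$ adjacent to $ij$. The least upper bound of $S(v)$ in $J_{ij}$ is fixed by $g$. High levels of $J_i$ are not fixed, because the sets $\Pi_i^+(\lambda)$ shrink to a point. Let $S(w)$ be the part of $J_{ij}$ above the highest fixed level over $S(v)$.

\begin{construct}
Take the tree dual to the tiling, with a ray through each side of the $n$--gon. These rays correspond to the cusps of $V$; call them {\em stable prongs}. Insert the extra vertices on the corresponding edges or rays. For each edge $ij$ of the tiling, exactly one vertex $v$ now has $S(v)$ cofinal in $J_{ij}$. Direct everything dual to $ij$ towards that vertex. Whenever $S(v)$ is cofinal in $J_i$, add an outgoing {\em unstable prong} from $v$ towards the corner $i$. Call the result $T_V$.
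\end{construct}

\begin{lem}\label{alternate}
The edges at each vertex of $T_V$ are directed alternately in and out. For each $i$ there is exactly one unstable prong towards $i$.
\end{lem}
\begin{proof}
Let $i$ be an index of a vertex $v$, and consider the two edges or stable prongs at $v$ adjacent to $i$. If $S(v)$ is cofinal in $J_i$, both are incoming, and an unstable prong separates them. Otherwise $v$ is a cell, and $S(v)$ has a least upper bound $\lambda$ in $J_i$. It is fixed by $g$, so $\sigma(\lambda)=\{i,j\}$ for some $j$. Since $J_j$ is open, $ij$ is an edge of the cell $v$. Its dual is outgoing at $v$, and the other one is incoming.

The path in the tree around the corner $i$ thus has no source, and both of its ends point inwards. So it has exactly one sink, and this is where the unstable prong is attached.
\end{proof}

Call this sink $t(i)$. Every vertex has valence at least $4$, and $T_V$ is invariant under the stabilizer of $V$. For a compact edge $v\to v'$ dual to $ij$, the interval $S(v)$ lies entirely below $S(v')$. Let $S(vv')\subset J_{ij}$ be the open interval consisting of these two and the levels between them.

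\subsection{Coherence}

Call a side {\em positive} if $a(\Pi_i)$ is the attracting fixed point of $g$. Call a vertex {\em positive} if $g$ moves $S(v)$ upwards. Otherwise call them negative.

\begin{thm}\label{coherent}
All sides of $V$ and all vertices of $T_V$ have the same sign.
\end{thm}
\begin{proof}
The side $\Pi_i$ and the vertex $t(i)$ have the same sign, since $\Pi_i^+(\lambda)$ shrinks to $a(\Pi_i)$ as $\lambda$ rises.

We claim that if an outgoing edge at $v$ is dual to $ij$, and $\Pi_i,\Pi_j$ are positive, then $v$ is positive. Let $\lambda$ be the least upper bound of $S(v)$ in $J_{ij}$. Both sides give the axis of $g$ in $\lambda$. Let $p,p'$ be its repelling and attracting ends. Write the labels as $\{e_i,e'_i\}$ and $\{e_j,e'_j\}$, with $e_i,e_j$ lying over $p$.

Since $\Pi_i$ is positive, the ray of $\Pi_i\cap\lambda$ towards $p$ converges in $\Pi_i$ to the ideal point $0$. By lemma~\ref{transport} it can be transported to all nearby leaves. So their geodesics in $\lambda$ also end at $p$. The same holds for $\Pi_j$. By lemma~\ref{follow},
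$$\phi_\mu(e_i)=D_{\lambda\mu}p=\phi_\mu(e_j)\qquad\text{for }\mu\in S(v).$$
The two geodesics in $\mu$ are distinct, so $\phi_\mu(e'_i)\ne\phi_\mu(e'_j)$.

Fix a transversal $x_\mu$ through a point of the axis in $\lambda$. Project $x_\mu$ and $\phi_\mu(e'_j)$ orthogonally to the geodesic of $\Pi_i$ in $\mu$. Let $b(\mu)$ be the signed distance from the first foot to the second, counted positively towards $e'_i$. As $\mu$ increases to $\lambda$, both $\phi_\mu(e'_i)$ and $\phi_\mu(e'_j)$ tend to $p'$, so $b(\mu)\to+\infty$. By equivariance $b(g\mu)=b(\mu)+\ell+o(1)$, where $\ell>0$ is the translation length of $g$ on $\lambda$. If $v$ were negative, $g^{-k}\mu$ would increase to $\lambda$ while $b(g^{-k}\mu)\to-\infty$. This proves the claim. Replacing $g$ by $g^{-1}$ gives the same claim for negative signs.

We now show that each vertex $v$ has the sign of all its sides, by induction from the sinks of the compact part of $T_V$. If $v\to v'$ is dual to $ij$, then $\Pi_i$ and $\Pi_j$ have the sign of $v'$ by induction, and so does $v$ by the claim. Every index $i$ of $v$ either occurs in this way or has $t(i)=v$. This completes the induction. Adjacent vertices share sides, so the theorem follows.
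\end{proof}

From now on we choose $g$ so that all signs are positive.

\section{The pseudo--Anosov flow}\label{flow}

\subsection{Closing the complementary regions}

Let $H,H'$ be the half--leaves facing each other across a cusp, both written as $\xi\ge0$. Away from the axis there is a transport $\pi$ from $H$ to $H'$, along gaps whose diameters tend to zero. Its boundary map $f:(0,\infty)\to(0,\infty)$ is a $g$--equivariant homeomorphism. It is increasing by theorem~\ref{coherent}. Put $f(0)=0$ and
$$G(\xi,y)=\bigl(f(\xi),\ f(\xi+y)-f(\xi)\bigr).$$
This is a $g$--equivariant homeomorphism $H\to H'$ which takes oriented orbits to oriented orbits.

The distance from $G(x)$ to $\pi(x)$ tends to zero as $x$ recedes from the axis. To see this, normalize coordinates so that $x$ and $\pi(x)$ are both $(0,1)$. By continuity of the metric and of $a$, the maps $\pi$ converge to the identity. They are uniform quasi--isometric embeddings on half--planes which exhaust the plane. So the maps $f$, and hence the maps $G$, converge to the identity as well.

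Choose these gluings equivariantly. By theorem~\ref{coherent}, the $n$ axes of each $V$ can be identified with one oriented line, equivariantly under the stabilizer of $V$. Slide each $G$ along orbits, within a bounded distance of the axis, so that it agrees with this identification. Let $\kappa:\til\Lambda\to\widehat N$ be the quotient by all the gluings, and let $N=\widehat N/\Gamma$.

\begin{thm}\label{pA}
$N$ is a closed $3$--manifold with universal cover $\widehat N$. The images of the orbits of $\Lambda$ are the orbits of a pseudo--Anosov flow $\psi$ on $N$. A region with $n$ sides gives a singular orbit with $n$ prongs.
\end{thm}
\begin{proof}
Glued points are close when they are far from the axes. So the equivalence relation is closed, $N$ is compact and metrizable, and $\Gamma$ acts freely and properly on $\widehat N$. The gluings respect oriented orbits, so their images form an oriented regular family of curves. By Whitney \cite{Wh}, such a family is the orbit family of a flow $\psi$ with flow boxes.

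A leaf of $\til\Lambda$ meets each chart in at most one plaque. Hence small sections of the lifted flow embed as open sets in its orbit space $\OO$. In a product chart, the gluings identify $(z,\xi)$ with $(z',\xi)$ when $z,z'$ are the ends of a gap. This turns the Cantor set of values of $z$ into an interval. An orbit not on a side thus has a rectangular neighborhood in $\OO$. An orbit on a side, other than the axis, has a neighborhood made of two half--rectangles. An axis has one made of $n$ half--rectangles glued cyclically. So $N$ is a manifold. It has two invariant transverse singular foliations, given by constant $z$ and by constant $\xi$. Call them stable and unstable respectively.

Orbits in one leaf of $\til\Lambda$ diverge in backward time, and $\kappa$ is injective on leaves. So every nondegenerate stable arc reaches a definite size in backward time. Every nondegenerate unstable arc meets the sides of two different regions $V$. The corresponding orbits converge forwards to distinct singular orbits of $\widehat N$, which are a definite distance apart. So the arc reaches a definite size in forward time.

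Two nearby points of a section are opposite corners of a small, possibly degenerate, rectangle, or are joined through a singular point by two such rectangles. If their orbits stay sufficiently close for all time, the rectangles persist and stay small. Their sides must then be points. Hence $\psi$ is expansive, and so pseudo--Anosov, with the prongs just described.

It remains to identify $\pi_1(N)$. We extend $\kappa$ equivariantly over $\til M$. In an interstice, send the gap from $x$ to $\pi(x)$ to the image of the geodesic from $G(x)$ to $\pi(x)$. These arcs tend to zero in diameter, so the extension is continuous. The boundary of each lifted gut maps to a single singular stable leaf, which is contractible, so the map extends over the guts. Thus $\widehat N$ is connected, and the surjection $\pi_1(N)\to\Gamma$ has a section. Since $N$ is aspherical, the cover corresponding to this section is homotopy equivalent to $M$, and so is a finite cover. The kernel of the surjection is therefore finite, and hence trivial.
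\end{proof}

By lemma~\ref{alternate}, the trees $T_V$ are data for a dynamic blowup of $\psi$. Let $\varphi$ be the resulting flow on $N$. Let $\OO^\sharp$ be its orbit space, and $\Theta:\til N\to\OO^\sharp$ the projection. A point of $\OO^\sharp$ is {\em regular} if it is neither a vertex nor on a compact edge of a tree.

\subsection{Shadows}

We assign a nonempty open interval $S(o)\subset L$ to each $o\in\OO^\sharp$. A regular $o$ is the image of one or two orbits of $\til\Lambda$. Let $S(o)$ be the intersection of their intervals $S(\Pi,\xi)$, which is nonempty by lemma~\ref{levels}(3). For a vertex, or a point of a compact edge, use $S(v)$ or $S(vv')$. Put
$$W=\{(o,\lambda)\in\OO^\sharp\times L:\ \lambda\in S(o)\},\qquad \Omega_\lambda=\{o:\ \lambda\in S(o)\}.$$
We shall identify $W$ with $\til N$. The {\em shadows} $\Omega_\lambda$ will then be the leaves of a foliation transverse to $\varphi$.

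A quadrant is determined by a side $\Pi_i$ and one of its cusps, shared say with $\Pi_k$. It has coordinates $z>0$, $\xi>0$, where $z=0$ is $\Pi_i$ and the cusp is on the side $\xi>0$. Its boundary in $\OO^\sharp$ consists of a stable prong, a directed path
$$v_1\to\dots\to v_r=t(i),$$
and an unstable prong. Here $S(v_1)$ is cofinal in $J_{ik}$. We also note that
\begin{equation}\label{axis}
S(\Pi_i,0)=S(t(i)).
\end{equation}
Indeed, both are cofinal $g$--invariant intervals of $J_i$ without fixed points. For the left side, this is because a $g$--invariant line in $\Pi_i$ accumulates at $0$.

\begin{lem}\label{open}
$W$ is open in $\OO^\sharp\times L$.
\end{lem}
\begin{proof}
Over regular points this is lemma~\ref{levels}(2). Let $v$ be a vertex on the boundary of a quadrant, and let $\mu\in S(v)$. We claim that
\begin{equation}\label{corner}
\mu\in S(\Pi_z,\xi_z)\quad\text{for all small }z\ge0\text{ and }\xi>0.
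\end{equation}
For $\xi>0$ the interval $S(\Pi_i,\xi)$ meets $J_{ik}$, by lemma~\ref{levels}(3). It is closed upwards in $J_i$, so it meets $S(v)$. The element $g$ acts by $\xi\mapsto c\xi$ with $c>1$. By compactness, $[1,c]\subset I(\Pi_i,\mu_1)$ for some $\mu_1\in S(v)$. By theorem~\ref{coherent}, $g^{-1}$ moves $S(v)$ downwards, so $(0,c]\subset I(\Pi_i,\mu_1)$. Translating, we find that $I(\Pi_i,\mu)$ contains an interval $(0,\delta)$. Transport of a half--plane about $[0,\delta]$ proves \eqref{corner}. If $v=t(i)$, the claim also holds for $\xi=0$, by \eqref{axis}.

By upward closure, \eqref{corner} holds uniformly for all levels near any given $\lambda\in J_i$ with $\lambda>\mu$. This applies to each $\lambda\in S(v)$, and to each $\lambda\in S(vv')$ if the edge $vv'$ bounds the quadrant. A small neighborhood of a point of an edge lies in that edge and the corners of its two quadrants. A small neighborhood of a vertex lies in the adjacent edges, prongs and corners of quadrants. Since $S(v)$ is contained in the interval of each adjacent edge, the lemma follows.
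\end{proof}

\begin{lem}\label{connected}
Each $\Omega_\lambda$ is nonempty and connected.
\end{lem}
\begin{proof}
Let $\Pi$ be a leaf meeting $\lambda$; there is one by lemma~\ref{sections}. For $\xi\in I(\Pi,\lambda)$, the orbits $(\Pi_z,\xi_z)$ on nearby leaves $\Pi_z\ne\Pi$ lie in $\Omega_\lambda$. By lemma~\ref{levels}(4), they determine a single component $\omega(\Pi)$ of $\Omega_\lambda$. The function $\omega$ is locally constant on $\til\Lambda\cap\lambda$. Every component occurs as a value, since components are open. As $\lambda$ is connected, it suffices to show that $\omega$ agrees on all sides of each $V\cap\lambda$.

Suppose $\lambda$ lies in some $S(v)$ or $S(vv')$. In the second case we may assume $\sigma(\lambda)$ has two elements, as otherwise the first case applies. By \eqref{corner}, each $\omega(\Pi_i)$ with $i\in\sigma(\lambda)$ is then the component containing that vertex or edge.

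Otherwise $\sigma(\lambda)=\{i,j\}$. Choose $\xi\ne0$ in $I(\Pi_i,\lambda)$, and let $\Pi_k$ be the side across the corresponding cusp. By lemma~\ref{levels}(3), $\lambda$ lies above an element of $J_{ik}$. If $k\ne j$, then $\lambda\notin J_{ik}$, so $\lambda$ lies above $S(v_1)$. But the levels of $J_i$ above $S(v_1)$ are covered by the intervals of the path $v_1\to\dots\to t(i)$, contrary to assumption. So $k=j$. Transport across the cusp shows that the orbit obtained by gluing $(\Pi_i,\xi)$ to $\Pi_j$ lies in $\Omega_\lambda$. Hence $\omega(\Pi_i)=\omega(\Pi_j)$.
\end{proof}

\subsection{Almost transversality}

For $x\in\til N$ write $S(x)=S(\Theta x)$. The next lemma says that the flow overtakes every level, locally uniformly.

\begin{lem}\label{escape}
Suppose $x_n\to x$ and $\gamma_n^{-1}\varphi^{t_n}(x_n)\to y$ in $\til N$, where $\gamma_n\in\Gamma$ and $t_n\to+\infty$. If $\lambda\in S(x)$ and $\mu\in S(y)$, then $\lambda<\gamma_n\mu$ for all large $n$.
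\end{lem}
\begin{proof}
We may pass to subsequences freely. We first treat two special cases.

{\bf Case (i): $x$ and $y$ lie on regular orbits.}
Blow down the orbit segments and lift them to $\til\Lambda$. They become segments from $\hat x_n$ to $\hat y_n$ on orbits $(\Pi_n,\xi_n)$, with lengths tending to infinity. We may assume that $\hat x_n$ and $\gamma_n^{-1}\hat y_n$ converge. The level $\lambda$ meets $\Pi_n$ a bounded distance from $\hat x_n$. By lemma~\ref{transport}, $\gamma_n\mu$ lies above the half--plane behind some point of the orbit a bounded distance from $\hat y_n$. This half--plane contains arbitrarily large balls about $\hat x_n$. So $\lambda<\gamma_n\mu$.

{\bf Case (ii): the segments stay close to the orbit of one vertex $v$.}
We may assume $\gamma_n=g^{k_n}$ with $k_n\to+\infty$. The point $\Theta x$ is $v$, or lies on an incoming edge or prong. In each case $S(x)$ lies in a set $J_{ij}$ in which $S(v)$ is cofinal, so $\lambda$ is below some element of $S(v)$. The point $\Theta y$ is $v$, or lies on an outgoing edge or prong. So $\mu$ is above some element of $S(v)$; for a prong this follows from \eqref{axis} and lemma~\ref{levels}(3). Since $g$ moves $S(v)$ upwards, $\lambda<\gamma_n\mu$ for large $n$.

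In general we divide the segments into a bounded number of pieces, with endpoints converging modulo $\Gamma$. Each piece will have bounded length or be as in case (i) or (ii). If $x$ is not regular, its forward orbit converges to a vertex orbit. After a bounded time, the segments enter a small closed neighborhood of that orbit, and they remain there for a time tending to infinity. If they leave it, the exit points converge modulo $\Gamma$ to a point on an outgoing edge or unstable prong. Repeat from that point. The tree has no cycles, so after boundedly many steps we reach a regular limit point or the end of the segment. Do the same backwards from $y$ on what remains. Any middle piece has regular limit points at both ends.

Choose a level in the interval $S$ of each limit point, making the same choice at both ends of a piece of bounded length. At least one piece is unbounded. The inequalities from the two cases then combine to give the lemma.
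\end{proof}

\begin{lem}\label{identify}
There is an equivariant homeomorphism $W\to\til N$ which commutes with the projections to $\OO^\sharp$.
\end{lem}
\begin{proof}
We use the usual device of averaging along orbits. By lemma~\ref{open}, there is an invariant locally finite cover of $\til N$ by small open sets $U_a$, with equivariantly chosen nondegenerate compact intervals $I_a\subset S(x)$ for all $x\in\ol{U_a}$. Let $\rho_a$ be an equivariant partition of unity for this cover. When $U_a$ meets $U_b$, choose equivariantly a nonatomic probability measure $\chi_{ab}$ whose support is the smallest interval containing $I_a\cup I_b$. The measure
$$\chi_x=\sum_{a,b}\rho_a(x)\rho_b(x)\,\chi_{ab}$$
varies continuously, and its support is a compact interval of $S(x)$.

Let $\lambda\in S(x)$. By lemma~\ref{escape} and compactness of $N$, the support of $\chi_{\varphi^s x}$ lies above $\lambda$ for large positive $s$, and below $\lambda$ for large negative $s$. This is locally uniform in $(x,\lambda)$. So
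$$\tau(x,\lambda)=\int_{-\infty}^\infty\Bigl(\chi_{\varphi^sx}\{\mu:\mu<\lambda\}-\mathbf 1_{s<0}\Bigr)\,ds$$
is finite and continuous. The supports sweep out all of $S(x)$, so $\tau(x,\cdot)$ is an increasing homeomorphism from $S(x)$ to $\R$. Also $\tau(\varphi^tx,\lambda)=\tau(x,\lambda)-t$. Hence
$$(\Theta x,\lambda)\longmapsto\varphi^{\tau(x,\lambda)}(x)$$
is a well defined equivariant continuous bijection $W\to\til N$. It is a homeomorphism by invariance of domain.
\end{proof}

We can now prove the main theorem.

\begin{thmA}
Every co--orientable taut foliation $\F$ of a closed, orientable, algebraically atoroidal $3$--manifold $M$ is almost transverse to a pseudo--Anosov flow with at least one singular orbit.
\end{thmA}
\begin{proof}
If $\F$ is $\R$--covered, then by \cite{C00,F02} it is transverse to a pseudo--Anosov flow obtained by collapsing a pair of very full genuine laminations. Their complementary regions give singular orbits.

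Otherwise co--orient $\F$ so that $L$ branches upwards. By theorems~\ref{genuine} and \ref{pA}, the flow $\psi$ on $N$ is pseudo--Anosov and has a singular orbit. By lemmas~\ref{open} and \ref{identify}, the slices $\Omega_\lambda\times\lambda$ of $W$ define a foliation $\F'$ of $N$ transverse to the blowup $\varphi$. By lemma~\ref{connected}, the leaf space of $\til\F'$ is $L$, with its given action of $\Gamma$. By lemma~\ref{recognize}, there is a homeomorphism $M\to N$ taking $\F$ to $\F'$. Pull back $\psi$ and $\varphi$.
\end{proof}

\subsection{Questions}

Theorem A supplies the flow in the conjectural picture of \cite[\S6.3]{C06}. We have not addressed the rest of that picture. In particular, is $\psi$ always quasigeodesic? And is the circle of \S\ref{circle} the boundary of its orbit space, with the structure of a universal circle given in \cite{LMT2}?

\end{document}
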